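\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\mathbf e}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\nh}{\nabla_{\rm h}}
\newcommand{\dvh}{\operatorname{div}_{\rm h}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\fH}{\mathfrak H}
\newcommand{\item@}[1]{\medskip\noindent$\bullet$ \underline{#1}\par\nobreak\smallskip}
\newtheorem{theorem}{Theorem}[section]
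\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Global well-posedness and sharp lifespan for Prandtl system]{Global well-posedness and sharp lifespan for Prandtl system with small and analytic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Prandtl system in dimension $d=2,3$ with a constant outflow of speed $\ka$, for data within $\ve$ of the error function profile in a tangentially analytic norm. We prove that the lifespan is at least $e^{c/\ve}$, and that this is optimal for $\ka=0$. As soon as $\ka\ge e^{-c/\ve}$ the solution is global; for $d=3$ this requires a low frequency condition on the cross flow. In particular, the two dimensional solutions which Zhang and Zhang constructed up to time $\ve^{-4/3}$ exist for all time. The main tool is a Crocco type transformation with respect to an auxiliary monotone scalar, which is coupled to the velocity by a rank one feedback.
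\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large time behavior of the Prandtl system with a uniform outflow, for $d=2,3$:
\begin{equation}\label{P}
\left\{\begin{array}{l}
\p_tu+u\cdot\nh u+v\p_yu-\p_y^2u=0,\qquad t>0,\ y>0,\\
\dvh u+\p_yv=0,\\
u|_{y=0}=0,\quad v|_{y=0}=0,\quad \lim_{y\to\infty}u=\ka\e,\\
u|_{t=0}=u_0.
\end{array}\right.
\end{equation}
Here $x$ belongs to $\R^{d-1}$ or $\T^{d-1}$, $\nh$ and $\dvh$ act in $x$, $\ka\ge0$, and $\e$ is the first coordinate vector. We write $u^\parallel=u\cdot\e$. When $d=3$, we call the second component $u^\perp$ the cross flow. System \eqref{P} has the explicit solution
\[
u^\ka(t,y)=\ka\,\phi\bigl(y/\sqrt{1+t}\bigr)\e,\qquad \phi(z)=\frac1{\sqrt\pi}\int_0^ze^{-z'^2/4}\,dz'.
\]

The term $v\p_yu$ costs one horizontal derivative, and the linearized problem may be ill-posed in Sobolev spaces \cite{GD}. The existence theory has therefore developed along two lines.

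$\bullet$ For $d=2$ and data monotone in $y$, the Crocco transformation gives local classical solutions \cite{OS} and global weak solutions \cite{XZ}. Jia, Lei and Yuan \cite{JLY} recently obtained global classical solutions of the inflow problem in this class.

$\bullet$ Without monotonicity, local well-posedness holds for analytic data \cite{SC,LCS} and for Gevrey data \cite{DG,LMY}. Large solutions may blow up \cite{EE,KVW}.

For analytic data of size $\ve$ and $\ka=\ve$, Zhang and Zhang \cite{ZZ} proved that the lifespan is at least of order $\ve^{-4/3}$, and asked whether this is sharp. Ignatova and Vicol \cite{IV} reached $\exp(\ve^{-1}/\log\ve^{-1})$ for $d=2$ and any $\ka$. They left open whether small solutions are global, and suggested that the answer may depend on the relative size of $\ka$ and $\ve$. Almost global results for $d=3$ are given in \cite{LZ,PX}. Paicu and Zhang \cite{PZ} proved a global result for an outflow which decays in time and data with $\int_0^\infty u_0\,dy=0$; see \cite{WWZ} for the Gevrey version. Their argument uses $\int_0^\infty u\,dy=0$ also at positive times, which means that $v\to0$ as $y\to\infty$. We impose no condition of this kind.

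We now describe the data and the solutions. On $\R_+$, let $L^2_k$ be the space with norm $\|f\|_k=\|(1+y^2)^{k/2}f\|_{L^2}$, and set
\[
\|f\|_{H^1_1}=\|f\|_1+\|f'\|_1,\qquad \|f\|_\cH=\|f\|_2+\|f'\|_1 .
\]
Elements of $\cH$ are required to vanish at $y=0$. We consider functions $f(x,y)=\int e^{ix\cdot\xi}\widehat f(\xi,y)\,d\nu(\xi)$. In the periodic case $\nu$ is the counting measure on $\Z^{d-1}$. In the case of $\R^{d-1}$ it is the Lebesgue measure plus a unit mass at the origin, so that $f$ may have a part independent of $x$. We set
\[
\|f\|_{\cA^p_\de}=\bigl\|e^{\de|\xi|}\|\widehat f(\xi)\|_\cH\bigr\|_{L^p(\nu)}.
\]

\begin{Def}\label{def}
An analytic solution on $[0,T]$ is a solution of \eqref{P} in the sense of distributions, with $v=-\int_0^y\dvh u\,dy'$, such that $w=u-u^\ka$ extends holomorphically to some strip $|\im x|<r$ and
\[
\sup_{t\le T}\sup_{|\im x|<r}\|w(t,x)\|_1^2+\int_0^T\sup_{|\im x|<r}\|\p_yw(t,x)\|_1^2\,dt<\infty.
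\]
The lifespan $T^*$ is the supremum of those $T$ for which such a solution exists.
\end{Def}

Our main theorem is the following.

\begin{theorem}\label{main}
Given $\de,\ka_0>0$ and $p\in(1,2]$, there are $c,C,\ga>0$ with the following property. Let $0\le\ka\le\ka_0$, $0<\ve\le c$, and
\[
u_0=\ka\phi(y)\e+w_0,\qquad \|w_0\|_{\cA^1_\de}\le\ve .
\]
Then \eqref{P} has a unique maximal analytic solution, and:
\begin{itemize}
\item[(1)] $T^*\ge e^{c/\ve}$.
\item[(2)] If $d=2$ and $\ka\ge e^{-c/\ve}$, then $T^*=\infty$.
\item[(3)] If $d=3$, $x\in\R^2$, $\ka\ge e^{-c/\ve}$, and $w_0^\perp$ has no part independent of $x$ and satisfies $\|w_0^\perp\|_{\cA^p_\de}\le N\le e^{c/\ve}$, then $T^*=\infty$.
\end{itemize}
Put $\ell=1$ in case {\rm(2)} and $\ell=\max(1,N/\ve)^{1/\ga}$ in case {\rm(3)}. In both cases, with $T_0=\ell/\min(\ka,1)$,
\begin{equation}\label{decay}
\|u(t)-u^\ka(t)\|_{L^\infty}\le C\ve\Bigl(\ka+\frac1{1+t}\Bigr)\min\Bigl\{1,\Bigl(\frac{T_0}{1+t}\Bigr)^\ga\Bigr\}.
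\end{equation}
\end{theorem}

Next we turn to the exact setting of \cite{ZZ}. Let $\Delta_k^{\rm h}$ be the horizontal dyadic blocks and $\|f\|_{\cB^{\sigma,0}}=\sum_{k\in\Z}2^{k\sigma}\|\Delta^{\rm h}_kf\|_{L^2(\R^d_+)}$. Fix a smooth function $\chi$ equal to $0$ for $y\le1$ and to $1$ for $y\ge2$.

\begin{corollary}\label{cor}
Let $x\in\R^{d-1}$, $\ka=\ve$ and $u_0=\ve\chi(y)\e+w_0$, where
\begin{equation}\label{ZZhyp}
\|e^{\frac{1+y^2}8}e^{\de|D|}w_0\|_{\cB^{\frac{d-1}2,0}}\le\ve
\end{equation}
and $\ve$ is small enough. If $d=2$, the solution of \cite[Theorem 1.1]{ZZ} extends to a unique global analytic solution. If $d=3$, then $T^*\ge e^{c/\ve}$. If moreover $\|e^{\frac{1+y^2}8}e^{\de|D|}w_0^\perp\|_{\cB^{\sigma,0}}\le e^{c/\ve}$ for some $\sigma\in[0,1)$, then $T^*=\infty$. The constant $c$ and the smallness of $\ve$ depend only on $\de,\chi,\sigma$.
\end{corollary}

Our last result shows that arbitrarily small solutions can break down.

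\begin{theorem}\label{blow}
Let $d=2$ and $\ka=0$. Assume that $u_0$ is odd in $x$, that $a_0=-\p_xu_0(0,\cdot)\ge0$, and that $m_0=\int_0^\infty\frac{y}{1+y^3}a_0\,dy>0$. Then $T^*\le e^{C/m_0}$ with an absolute constant $C$. Consequently
\[
e^{c/\ve}\le T^*\le e^{C/\ve}
\]
for all small $\ve$ in each of the following cases, where $g(y)=ye^{-y^2}$:
\begin{itemize}
\item[(a)] $d=2$, $\ka=0$, and $u_0=-\ve xe^{-x^2}g(y)$ or $u_0=-\ve g(y)\sin x$;
\item[(b)] $d=3$, $x\in\T^2$, $0\le\ka\le\ka_0$, and $u_0=(\ka\phi(y),-\ve g(y)\sin x_2)$.
\end{itemize}
\end{theorem}

\begin{rmk}
Some comments on these statements are in order.
\begin{itemize}
\item[(1)] Theorems \ref{main} and \ref{blow} answer the question of \cite{IV}. In dimension two, small solutions are global for every $\ka>0$, and need not be global for $\ka=0$. We assume neither monotonicity nor a moment condition, and algebraic decay in $y$ replaces Gaussian decay. Unlike in \cite{IV}, our constants depend on an upper bound for $\ka$.
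\item[(2)] By case (b) of Theorem \ref{blow}, part (1) of Theorem \ref{main} is optimal on $\T^2$ for every $\ka$. Thus three dimensional global existence needs some dispersion of the cross flow.
\item[(3)] Two borderline questions are not settled here. One is global existence for $d=2$ and $0<\ka<e^{-c/\ve}$. The other is global existence on $\R^2$ under \eqref{ZZhyp} alone, which is the endpoint $\sigma=1$ of Corollary \ref{cor}. We do not claim that the rate in \eqref{decay} is optimal, nor that the analytic radius at fixed $y$ is bounded below as $t\to\infty$.
\end{itemize}
\end{rmk}

Let us explain the idea. Suppose that a scalar $\Theta$ is transported and diffused by the flow, and increases from $0$ at the wall to $1$ at infinity. Then $u-\ka\Theta\e$ solves the same scalar equation, with zero boundary values. If $\Theta$ is taken as the normal coordinate, the term $\ka v\p_y\phi$, which limits the lifespan in \cite{ZZ}, disappears from the velocity equation. This works for $d=3$ too, and $u$ need not be monotone. What remains decays like $1/t$, which just fails to be integrable because of the first Dirichlet mode of the heat equation. When $\ka>0$ we add to the equation of $\Theta$ a rank one source, which moves this mode out of $u^\parallel-\ka\Theta$ and into the coordinate. The same mode of the cross flow is damped by the shear.

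The transformation is a variant of Crocco's \cite{OS}, in the spirit of the classical Crocco--Busemann relation between velocity and temperature. It is related to the auxiliary unknowns of \cite{DG,LMY} and to the good unknown of \cite{IV}. The decreasing analytic radius is Chemin's device \cite{Ch}, as used in \cite{ZZ}. We also use hypocoercive functionals \cite{Vi,DMS}, the splitting method of \cite{GMM} and Angenent's parameter trick \cite{An}. The proof of Theorem \ref{blow} combines the reduction of \cite{EE}, a weighted inequality of the type used in \cite{KVW}, and the test function argument of \cite{IS}.

Section \ref{s2} introduces the new variables and the function spaces. The solutions are constructed in Section \ref{s3}. Uniqueness and Corollary \ref{cor} are proved in Section \ref{s4}, and Theorem \ref{blow} in Section \ref{s5}.

We write $\w a=1+|a|$, $\p_1=\e\cdot\nh$ and $\xi_1=\xi\cdot\e$. The norm and the inner product of $L^2(\R_+)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Unless otherwise stated, the constant in $a\lesssim b$ depends only on $\de,\ka_0,p$. The product of two functions corresponds to the convolution $*$ of the measures $\widehat f\,d\nu$, for which $\|f*g\|_{L^1(\nu)}\le\|f\|_{L^1(\nu)}\|g\|_{L^1(\nu)}$.

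\section{Change of variables and functional framework}\label{s2}

Let $s=\log(1+t)$, and let $z>0$ denote the new normal variable. The scalar $\Theta$ of the introduction will be $\phi(z)$. Set
\[
A=\p_z^2+\frac z2\p_z,\quad L=A+1,\quad \beta(z)=ze^{-z^2/4},\quad Pf=\phi'\beta\int_0^\infty\beta f\,dz .
\]
Let $\iota(s)=\mathbf 1_{s\ge s_0}$, where the integer $s_0\ge1$ is chosen below. The unknowns are a vector $W(s,x,z)$ and a scalar $J=1+j(s,x,z)$. The feedback is
\[
B=\frac{\iota(s)}{\ka e^s}\,\beta(z)\int_0^\infty\beta W^\parallel dz,\qquad\text{so that}\qquad \ka e^s\phi'B=\iota PW^\parallel,
\]
with $B=0$ for $s<s_0$. We shall solve
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\p_sW+\ka e^s\phi\,\p_1W-LW+\iota(PW^\parallel)\e=N_1,\\[2pt]
\p_sj+\ka e^s\phi\,\p_1j-j_{zz}+\frac z2j_z+j=\dvh W+B_z+N_2,\\[2pt]
W|_{z=0}=0,\quad j_z|_{z=0}=0,\quad W|_{s=0}=w_0,\quad j|_{s=0}=0,
\end{array}\right.
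\end{equation}
where
\begin{align*}
N_1&=-W\cdot\nh W-BW_z+(2j+j^2)AW,\\
N_2&=-W\cdot\nh j-Bj_z+j(\dvh W+B_z)+(2j+j^2)\bigl(j_{zz}-\tfrac z2j_z\bigr)-\tfrac32j^2-\tfrac12j^3 .
\end{align*}

\begin{lemma}\label{change}
Let $(W,j)$ be a real solution of \eqref{sys} with $|j|\le\frac14$. Assume that, in $s>0$, $z>0$, it is locally Lipschitz together with all its derivatives in $(x,z)$. Assume also that $W$, $j$ and their horizontal derivatives are locally $L^2_sH^2_z\cap H^1_sL^2_z$ up to $z=0$. Then
\begin{equation}\label{back}
Y=e^{s/2}\int_0^z\frac{dz'}J,\qquad u(t,x,Y(s,x,z))=\ka\phi(z)\e+e^{-s}W(s,x,z)
\end{equation}
defines a solution of \eqref{P}.
\end{lemma}

\begin{proof}
Put $U=\ka e^s\phi\e+W$, $V=JJ_z-\frac z2J^2+B$ and $\mathcal D=\p_s+U\cdot\nh+V\p_z$, and define $v=e^{-s}\mathcal DY$. The map $(s,x,z)\mapsto(t,x,Y)$ sends $\mathcal D$ to $e^s(\p_t+u\cdot\nh+v\p_y)$, and $J\p_z$ to $e^{s/2}\p_y$. Hence $e^s(\p_t+u\cdot\nh+v\p_y-\p_y^2)$ corresponds to
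\[
\mathcal D-(J\p_z)^2=\p_s+U\cdot\nh-J^2A+B\p_z .
\]
Since $A\phi=0$, the first equation of \eqref{sys} says exactly that this operator annihilates $\ka\phi\e+e^{-s}W$.

By the transformation rule for the divergence,
\[
e^s(\dvh u+\p_yv)=Y_z^{-1}\bigl(\p_sY_z+\dvh(UY_z)+\p_z(VY_z)\bigr).
\]
As $Y_z=e^{s/2}/J$, the right side multiplied by $-J$ equals
\[
J_s+U\cdot\nh J+BJ_z-J^2\bigl(J_{zz}-\tfrac z2J_z\bigr)+\tfrac12J(J^2-1)-J(\dvh W+B_z).
\]
This vanishes by the second equation of \eqref{sys}. Finally $Y=V=0$ at $z=0$, so that $u=v=0$ at $y=0$, and $Y=z$ at $s=0$.
\end{proof}

We next fix the parameters. Let $\ga_0\le\frac1{10}$ be the absolute constant of Lemma \ref{long} below, and let $\ga=\min\{\ga_0,\frac12(1-\frac1p)\}$. We work on $0\le s<S$, in one of two cases.
\begin{itemize}
\item[(A)] For part (1) of Theorem \ref{main}: $S=s_0=1+\lceil c/\ve\rceil$. Then $B=0$.
\item[(G)] For parts (2) and (3): $S=\infty$ and $s_0=1+\lceil\log_+(1/\ka)+\log\ell\rceil$. Then $\ka e^s\ge1$ wherever $\iota\neq0$.
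\end{itemize}
For a large constant $K$ we set
\[
\lam_0=K\ve,\qquad \lam(s)=\lam_0e^{-\ga(s-s_0)_+},\qquad \Phi(s,\xi)=\Bigl(\frac\de2-\int_0^s\lam\,ds'\Bigr)\w\xi,
\]
\[
\Lam(s,\xi)=-\p_s\Phi=\lam\w\xi,\qquad M(s,\xi)=\w\xi+\lam^{-1}=\lam^{-1}(1+\Lam).
\]
In both cases $\ve(s_0+1/\ga)\lesssim c\log(1/c)$. Once $K$ is fixed, we can therefore take $c$ so small that
\begin{equation}\label{small}
\lam_0\le1,\qquad \int_0^S\lam\,ds\le\frac\de4 .
\end{equation}
This is the only use of the conditions $\ka\ge e^{-c/\ve}$ and $N\le e^{c/\ve}$. It follows that
\begin{equation}\label{sub}
\begin{gathered}
\Phi\ge\tfrac\de4\w\xi,\qquad \Phi(s,\xi)\le\Phi(s,\eta)+\Phi(s,\xi-\eta),\\
M(s,\xi)\le M(s,\eta)\w{\xi-\eta},\qquad \w\xi\le M\le2\w\xi/\lam .
\end{gathered}
\end{equation}

For a fixed frequency $\xi$ and a time interval $I$, we use the following norms on functions of $(s,z)$:
\begin{align*}
\|f\|_{E_k}&=\|f\|_{L^2(I;L^2_k)}\quad(k=0,1,2),\qquad \|f\|_{E_\infty}=\|\w zf\|_{L^\infty(I\times\R_+)},\\
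\|f\|_X&=\|f\|_{L^\infty(I;H^1_1)}+\|f_{zz}\|_{E_1}+\|\Lam f\|_{E_1},\\
\|f\|_{X'}&=\|f\|_X+\|f\|_{L^\infty(I;L^2_2)}+\|f_z\|_{E_2}.
\end{align*}
As in the Chemin--Lerner spaces, time norms are taken before the frequencies are summed.

\begin{Def}
Let $I_m=[m,m+1]$ for integers $0\le m<S$. For a weight $\omega(s,\xi)$ and one of the above norms $E$, set
\[
[f]_{\omega,E}(\xi)=\sup_m\ \omega(m,\xi)\,\|e^\Phi\widehat f(\cdot,\xi,\cdot)\|_{E(I_m)} .
\]
We define
\begin{align*}
\|W\|_\cW&=\|[W]_{\w\xi/\lam,X'}\|_{L^1(\nu)},& \|j\|_\cJ&=\|[j]_{M,X}\|_{L^1(\nu)},\\
\|F\|_\cF&=\|[F]_{M/\lam,E_2}\|_{L^1(\nu)},& \|G\|_\cG&=\|[G]_{M,E_1}\|_{L^1(\nu)} .
\end{align*}
In case {\rm(G)} with $d=3$, we add $\|[W^\perp]_{\w\xi/\lam_0,X'}\|_*$ to $\|W\|_\cW$ and $\|[F^\perp]_{M/\lam_0,E_2}\|_*$ to $\|F\|_\cF$, where
\[
\|g\|_*=\sup_{a\in\R}\int\varpi(\xi_1-a)|g(\xi)|\,d\nu(\xi),\qquad \varpi(a)=1+|\ell a|^{-\ga}.
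\]
\end{Def}

A function with $\|g\|_*<\infty$ carries no mass at the origin. By translation invariance,
\begin{equation}\label{module}
\|f*g\|_*\le\|f\|_{L^1(\nu)}\|g\|_* .
\end{equation}
If $\omega(s,\xi)\le\omega_1(s,\eta)\omega_2(s,\xi-\eta)$, then \eqref{sub} gives the product rule
\begin{equation}\label{prod}
[fg]_{\omega,E_{k+1}}\lesssim[f]_{\omega_1,E_\infty}*[g]_{\omega_2,E_k},\qquad k=0,1,
\end{equation}
and the same rule holds with $E_\infty$ in all three places.

\section{The proof of the existence part of Theorem \ref{main}}\label{s3}

At a fixed frequency, the transport by the shear is the multiplication by $i\al(s)\phi(z)$, where $\al(s)=\al_0e^s$ and $\al_0=\ka\xi_1$. We need two one dimensional estimates which are uniform in $\al_0\in\R$. They are proved at the end of this section.

\begin{lemma}\label{long}
Consider, with the Dirichlet condition, one of the equations
\begin{itemize}
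\item[(a)] $f_s+i\al\phi f-Lf+\iota Pf=0$, for which we put $s_*=s_0$;
\item[(b)] $f_s+i\al\phi f-Lf=0$, for which we put $s_*=\log_+(1/|\al_0|)\in[0,\infty]$.
\end{itemize}
Let $\vartheta(s,s')$ be the length of $[s',s]\cap[s_*,\infty)$. There are absolute constants $C$ and $0<\ga_0\le\frac1{10}$ such that
\[
\|f(s)\|_2\le Ce^{-\ga_0\vartheta(s,s')}\|f(s')\|_2,\qquad 0\le s'\le s .
\]
\end{lemma}

\begin{lemma}\label{maxreg}
Let $I=[s_1,s_2]$ have length at most $2$, and let $\Lam(s)\ge0$ satisfy $|\Lam'|\le\Lam$. Suppose that
\begin{equation}\label{model}
f_s+i\al\phi f+\Lam f-f_{zz}+\tfrac z2f_z=F,
\end{equation}
with the Dirichlet or the Neumann condition. Then, with an absolute constant,
\[
\|f\|_{X(I)}\lesssim\|f(s_1)\|_{H^1_1}+\bigl(|\al(s_1)|^{1/3}+\Lam(s_1)^{1/2}\bigr)\|f(s_1)\|_1+\|F\|_{E_1(I)} .
\]
\end{lemma}

Throughout this section we abbreviate
\[
a=[W]_{\w\xi/\lam,X'},\qquad a^\perp=[W^\perp]_{\w\xi/\lam_0,X'},\qquad b=[j]_{M,X}.
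\]
Note that $\|f\|_{E_\infty}\lesssim\|f\|_X$, and that $M|\xi|\le\lam^{-1}\w\xi(1+\Lam)$. Together with \eqref{sub} and the bound $\iota/(\ka e^s)\le1$, this yields
\begin{equation}\label{basic}
\begin{aligned}
&[W]_{\w\xi/\lam,E_\infty}+[W_z]_{\w\xi/\lam,E_1}+[AW]_{\w\xi/\lam,E_1}+[\nh W]_{M,E_1}\lesssim a,\\
&[B]_{M,E_\infty}+[B_z]_{M,E_1}\lesssim a,\\
&[j]_{M,E_\infty}+[j]_{M,E_1}+[j_z]_{M,E_1}+[j_{zz}]_{M,E_1}+[\nh j]_{\lam M,E_1}\lesssim b .
\end{aligned}
\end{equation}

We first consider the linear system obtained from \eqref{sys} by replacing $(N_1,N_2)$ with given functions $(F,G)$. For each $\xi$ it is a triangular linear parabolic system, and it has a unique solution. We claim that
\begin{equation}\label{lin}
\|W\|_\cW+\|j\|_\cJ\le C_0\bigl(K^{-1}+\|F\|_\cF+\|G\|_\cG\bigr),
\end{equation}
where $C_0$ depends only on $\de,\ka_0,p$, and the term $K^{-1}$ is absent for zero data.

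\medskip\noindent$\bullet$ \underline{Estimate of $W^\parallel$, and of $W^\perp$ in case (A)}\par\smallskip

Let $f$ be a component of $e^\Phi\widehat W(\cdot,\xi,\cdot)$, and let $F_\Phi$ be the same component of $e^\Phi\widehat F$. Then $f$ solves equation (a) or (b) of Lemma \ref{long}, with the additional term $\Lam f$ on the left and the source $F_\Phi$. Hence
\begin{equation}\label{duh}
\|f(s)\|_2\lesssim e^{-\ga_0\vartheta(s,s')}\|f(s')\|_2+\int_{s'}^se^{-\ga_0\vartheta(s,r)-\int_r^s\Lam}\|F_\Phi(r)\|_2\,dr .
\end{equation}
Put $q=[F]_{M/\lam,E_2}$ and $\mu=\w\xi/M=\Lam/(1+\Lam)$. Then
\[
\|F_\Phi\|_{E_2(I_m)}\le q\,\lam(m)\mu(m)/\w\xi .
\]
We have $\mu\le\min(1,\Lam)$, and both $\mu$ and $\lam$ vary by a bounded factor on each $I_m$. So for $s\in I_m$,
\begin{equation}\label{sum}
\sum_{m'\le m}\mu(m')\sup_{r\in I_{m'},\,r\le s}e^{-\int_r^s\Lam}\lesssim\int_0^{m+1}\mu(r)e^{-\int_r^{m+1}\mu}\,dr\le1 .
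\end{equation}
Suppose that $e^{-\ga_0\vartheta(s,r)}\le\lam(s)/\lam(r)$ for all $s'\le r\le s$. Then \eqref{duh} and \eqref{sum} give
\begin{equation}\label{lev0}
\frac{\w\xi}{\lam(s)}\|f(s)\|_2\lesssim\frac{\w\xi}{\lam(s')}\|f(s')\|_2+q .
\end{equation}
The assumption holds with $s'=0$ for $W^\parallel$, because $s_*=s_0$ and $\ga\le\ga_0$. It also holds for $W^\perp$ in case (A), where $\lam$ is constant.

We now upgrade this bound. The energy estimate in $L^2_2$ gives
\[
\|f_z\|_{E_2(I_m)}\lesssim\|f(m)\|_2+\|F_\Phi\|_{E_2(I_m)} .
\]
Moreover $f$ solves \eqref{model} with the source $F_\Phi+zf_z+f-\iota Pf$ (without the last term for the cross flow), which is thus controlled in $E_1$. For $m=0$ we apply Lemma \ref{maxreg} to $f$. For $m\ge1$ we apply it on $\tilde I_m=I_{m-1}\cup I_m$ to $f$ multiplied by a cut-off in time which vanishes at $m-1$. With $\tilde I_0=I_0$, we find
\begin{equation}\label{up}
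\|f\|_{X'(I_m)}\lesssim\sup_{\tilde I_m}\|f\|_2+\|F_\Phi\|_{E_2(\tilde I_m)}+\mathbf 1_{m=0}\w\xi^{1/2}\|f(0)\|_\cH .
\end{equation}
Set $D(\xi)=\lam_0^{-1}\w\xi^{3/2}e^{\de\w\xi/2}\|\widehat w_0(\xi)\|_\cH$. By \eqref{lev0} and \eqref{up}, the components under consideration contribute at most $C(D+q)$ to $a$. Finally $\|D\|_{L^1(\nu)}\lesssim\ve/\lam_0=K^{-1}$.

\medskip\noindent$\bullet$ \underline{Estimate of $W^\perp$ in case (G)}\par\smallskip

Let $q^\perp=[F^\perp]_{M/\lam_0,E_2}$, and let $D^\perp$ be defined like $D$ from $w_0^\perp$. If we discard $\vartheta$ in \eqref{duh} and use \eqref{sum}, we get
\begin{equation}\label{perp}
\lam_0^{-1}\w\xi\|f(s)\|_2\lesssim D^\perp+q^\perp\qquad(s\ge0).
\end{equation}
By \eqref{up}, it follows that $a^\perp\lesssim D^\perp+q^\perp$.

Here $s_*=\log_+(1/|\ka\xi_1|)$, so that $(s_*-s_0)_+\le\log_+(1/|\ell\xi_1|)$. Thus $\lam_0/\lam(s)\le\varpi(\xi_1)$ for $s\le s_*$. We use \eqref{perp} for $s\le s_*$, and \eqref{lev0} with $s'=s_*$ for $s\ge s_*$. After applying \eqref{up}, we obtain
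\[
[W^\perp]_{\w\xi/\lam,X'}\lesssim\varpi(\xi_1)(D^\perp+q^\perp)+q .
\]
The $L^1(\nu)$ norm of the right side is at most $\|D^\perp\|_*+\|q^\perp\|_*+\|q\|_{L^1(\nu)}$. Since $\ga p/(p-1)\le\frac12$, H\"older's inequality and the definition of $\ell$ give
\[
\|D^\perp\|_*\lesssim\lam_0^{-1}(\ve+\ell^{-\ga}N)\lesssim K^{-1}.
\]
This proves \eqref{lin} for $W$.

\medskip\noindent$\bullet$ \underline{Estimate of $j$}\par\smallskip

Let $f=e^\Phi\widehat j$ and $\tilde G=\dvh W+B_z+G$. By \eqref{basic}, $[\tilde G]_{M,E_1}\lesssim a+[G]_{M,E_1}$. The weight $\omega=2+z^2$ satisfies $\omega'(0)=0$ and $\frac12\omega''+\frac14(z\omega)'-\omega=-\frac14\omega$. The energy estimate in $L^2(\omega\,dz)$ therefore gives
\[
\|f(s)\|_1\lesssim\int_0^se^{-(s-r)/4}\|e^\Phi\widehat{\tilde G}(r)\|_1\,dr .
\]
Since $M(s,\xi)\le e^{\ga(s-r)}M(r,\xi)$ and $\ga<\frac14$, we deduce that $M\|f(s)\|_1\lesssim[\tilde G]_{M,E_1}$. Applying Lemma \ref{maxreg} as in \eqref{up}, we get $b\lesssim a+[G]_{M,E_1}$. This completes the proof of \eqref{lin}.

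\medskip\noindent$\bullet$ \underline{Estimate of $N_1$ and $N_2$}\par\smallskip

We combine \eqref{sub}, \eqref{prod} and \eqref{basic}. First, $[2j+j^2]_{M,E_\infty}\lesssim b+b*b$. For the terms of $N_1$,
\begin{align*}
[W\cdot\nh W]_{M/\lam,E_2}&\lesssim[W]_{\w\xi/\lam,E_\infty}*[\nh W]_{M,E_1}\lesssim a*a,\\
[BW_z]_{M/\lam,E_2}&\lesssim[B]_{M,E_\infty}*[W_z]_{\w\xi/\lam,E_1}\lesssim a*a,\\
[(2j+j^2)AW]_{M/\lam,E_2}&\lesssim[2j+j^2]_{M,E_\infty}*[AW]_{\w\xi/\lam,E_1}\lesssim(b+b*b)*a .
\end{align*}
In each term of $N_1^\perp$ the last factor is a derivative of $W^\perp$. Multiplying its weight by $\lam/\lam_0$ gives
\[
[N_1^\perp]_{M/\lam_0,E_2}\lesssim(a+b+b*b)*a^\perp ,
\]
to which \eqref{module} applies. For $N_2$ we have
\[
[W\cdot\nh j]_{M,E_1}\lesssim[W]_{\w\xi/\lam,E_\infty}*[\nh j]_{\lam M,E_0}\lesssim a*b .
\]
Each remaining term is the product of a factor controlled by $[\,\cdot\,]_{M,E_\infty}$ and a factor controlled by $[\,\cdot\,]_{M,E_0}$; note here that $[zj_z]_{M,E_0}\le[j_z]_{M,E_1}$. Hence $[N_2]_{M,E_1}\lesssim(a+b+b*b)*b$.

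These estimates are multilinear. Thus $(N_1,N_2)$ is a sum of bounded quadratic and cubic maps from $\cW\times\cJ$ to $\cF\times\cG$, with bounds independent of $K$, $\ve$ and $S$.

\begin{proof}[Proof of the existence part of Theorem \ref{main}]
\emph{Step 1: solution of \eqref{sys}.}
Choose a small $r_0>0$, and then a large $K$. By \eqref{lin} and the above estimates, the map which sends $(W,j)$ to the solution of the linear system with source $(N_1,N_2)$ is a $\frac14$-contraction from the ball of radius $r_0$ of $\cW\times\cJ$ into the ball of radius $r_0/4$. Its fixed point is real and has norm at most $2C_0/K$. Since $M\ge1/\lam$ and $\Phi\ge\frac\de4\w\xi$,
\begin{equation}\label{point}
\sup_{|\im x|\le\de/4}\bigl(\|W(s,x)\|_{H^1_1}+\|j(s,x)\|_{H^1_1}\bigr)\lesssim\lam(s)/K=\ve e^{-\ga(s-s_0)_+} .
\end{equation}
Decreasing $c$, we may assume that $|j|\le\frac14$ on this strip for every element of the ball of radius $r_0$.

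We have obtained analyticity in $x$ at fixed $z$, whereas Definition \ref{def} requires it at fixed $y$. To pass from one to the other we need some analyticity in $z$. Fix a finite integer $S'\le S$ and restrict all norms to $[0,S']$. In Steps 2--4 the constants may depend on $S'$ and $\ve$.

\smallskip
\emph{Step 2: analyticity in $z$.}
Let $\Gamma_\theta(s,z)=z+\theta s\tanh z$. For small real $\theta$, the pair $(W,j)(s,x,\Gamma_\theta(s,z))$ has the same initial and boundary conditions as $(W,j)$, and its norm is at most twice as large. It solves the system obtained from \eqref{sys} by the substitutions
\[
\p_z\to(\p_z\Gamma_\theta)^{-1}\p_z,\qquad \p_s\to\p_s-\theta\tanh z\,(\p_z\Gamma_\theta)^{-1}\p_z,\qquad dz\to\p_z\Gamma_\theta\,dz,
\]
and $z\to\Gamma_\theta$ in the coefficients. This system makes sense for small complex $\theta$ and depends holomorphically on $\theta$.

Its linear part differs from that of \eqref{sys} by terms of the form
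\[
O(\theta)e^{-z}\p_z^2,\qquad O(\theta)\p_z,\qquad O(\theta)e^{-z^2/8}\p_1,
\]
acting on each unknown separately, and by $O(\theta)$ changes in the Gaussian kernels of $P$ and $B_z$. On $[0,S']$ the weights $M$, $M/\lam$, $M/\lam_0$, $\w\xi/\lam$ and $\w\xi/\lam_0$ are all comparable to $\w\xi$, and $\|\w\xi f\|_{E_1}\le C\|f\|_X$. Hence these terms map $\cW\times\cJ$ to $\cF\times\cG$ with norm $O(|\theta|)$. For the same reason the multilinear terms change by $O(|\theta|)$ in norm.

Consequently there is $\theta_0\in(0,1/(4S'))$ such that, for $|\theta|<2\theta_0$, the new system is again solved by contraction in the ball of radius $r_0$. Its solution $(W^\theta,j^\theta)$ is holomorphic in $\theta$, as a uniform limit of holomorphic iterates. For real $\theta$ it coincides with $(W,j)\circ\Gamma_\theta$, by uniqueness of the fixed point.

It follows that, for $s,z>0$, the functions $W$ and $j$ extend holomorphically in $(x,\zeta)$ to $|\im x|<\de/4$ and
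\[
\zeta\in\Omega_{s,z}=\{|\zeta-z|<\theta_0s\tanh z\}.
\]
These extensions agree on overlapping discs, since the discs are centered on the real axis. They satisfy $|j|\le\frac14$. Cauchy's formula on $|\theta|=\frac32\theta_0$ and Minkowski's inequality give
\begin{equation}\label{major}
\sup_{|\im x|<\de/4}\ \sup_{\zeta\in\Omega_{s,z}}\bigl(|W|+|W_\zeta|\bigr)\le W^\sharp(s,z),\qquad \sup_{s\le S'}\|W^\sharp(s)\|_1<\infty .
\end{equation}
In view of \eqref{sys}, the regularity assumed in Lemma \ref{change} now holds. So \eqref{back} solves \eqref{P}.

\smallskip
\emph{Step 3: behavior of $j$ at $s=0$.}
We claim that, uniformly for $|\im x|\le\de/8$,
\begin{equation}\label{js}
k(s):=\sup_{s'\le s}\bigl(\|\w zj(s',x)\|_{L^\infty}+\|j(s',x)\|_1\bigr)\le Cs .
\end{equation}
By \eqref{point} it suffices to consider small $s$, for which $B=0$. We have
\[
j_s-j_{zz}+\tfrac z2j_z=G_1+G_2,\qquad G_2=(2j+j^2)\bigl(j_{zz}-\tfrac z2j_z\bigr).
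\]
The term $G_1$ contains no derivative in $z$. It is bounded in $H^1_1$ by \eqref{point} and Cauchy's inequality in $x$. Also $\|G_2\|_{L^2(0,s;L^2_1)}\le Ck(s)$, because $j\in\cJ$.

The Neumann semigroup of $\p_z^2-\frac z2\p_z$ is $f\mapsto(e^{(1-e^{-s})\p_z^2}f)(e^{-s/2}z)$, acting on even extensions. For $s\le1$ it is bounded on $L^2_1$ and on $H^1_1$, and it maps $L^2_1$ to $\w z^{-1}L^\infty$ with norm at most $Cs^{-1/4}$. Duhamel's formula gives $k(s)\le Cs+Cs^{1/4}k(s)$, which proves \eqref{js}.

\smallskip
\emph{Step 4: return to the variable $y$.}
Let $H(s,x,\zeta)=\int_0^\zeta J^{-1}d\zeta'$ and $\eta=e^{-s/2}y$. We have $|H_\zeta-1|\le\frac13$. For real $z$, \eqref{js} gives $|H(s,x,z)-z|\le Cs\tanh z$. By Cauchy's inequality, $|\nh H(s,x,z)|\le Cs\tanh z$ when $|\im x|\le\de/16$.

Given a complex $x$, let $z>0$ solve $H(s,\re x,z)=\eta$. If $|\im x|<r$ and $r$ is small enough, then
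\[
|H(s,x,z)-\eta|\le\tfrac13\theta_0s\tanh z .
\]
The map $\zeta\mapsto\zeta-H(s,x,\zeta)+\eta$ is a $\frac13$-contraction on $\Omega_{s,z}$. It therefore has a unique fixed point $\zeta$ there, which lies in the closed concentric disc of half the radius. By this uniqueness and the implicit function theorem, $\zeta$ is holomorphic in $x$, and $\p_\eta\zeta=J$. Hence
\[
u-u^\ka=\ka\bigl(\phi(\zeta)-\phi(\eta)\bigr)\e+e^{-s}W(s,x,\zeta)
\]
is holomorphic in $|\im x|<r$. We have $|\zeta-\eta|\le C$ and $\frac34\le dz/d\eta\le\frac54$. So \eqref{major} shows that $u-u^\ka$ is bounded in $H^1_1$, uniformly for $s\le S'$ and $|\im x|<r$.

Thus $u$ is an analytic solution on $[0,e^{S'}-1]$. Since $S'\le S$ is arbitrary, the lower bounds on $T^*$ in (1)--(3) follow. Finally, for real $x$ we have $|\zeta-\eta|\lesssim\|j\|_{L^1_z}\lesssim\|j\|_1$. Therefore \eqref{decay} follows from \eqref{point} and $e^{s_0}\le e^2T_0$.
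\end{proof}

We still owe the proofs of the two lemmas. For fixed $\al_0$ the potential $i\al\phi$ is bounded on bounded time intervals, and the drift can be removed by a dilation. The computations below are therefore justified for smooth, rapidly decaying data and sources, and the estimates extend by density.

\begin{proof}[Proof of Lemma \ref{long}]
We first work in $\fH=L^2(\R_+,e^{z^2/4}dz)$, with inner product $(\cdot,\cdot)_\fH$. There the Dirichlet operator $L$ is self-adjoint, being conjugate to a harmonic oscillator. Its eigenvalues are $0,-1,-2,\dots$, and its kernel is spanned by $e_0=\beta/\|\beta\|_\fH$. Write $f=f_0e_0+f_1$ with $f_1\perp e_0$. Then
\[
\frac12\frac d{ds}\|f\|_\fH^2\le-\|f_1\|_\fH^2-\frac\iota{\sqrt\pi}\Bigl|\int_0^\infty\beta f\,dz\Bigr|^2,
\]
where the last term is absent in case (b). So the norm never increases. In case (a), for $s\ge s_0$ the right side is at most $-c\|f\|^2_\fH$, because $\int\beta e_0\,dz\ne0$.

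In case (b), let $\phi_*=(\phi e_0,e_0)_\fH$ and $\psi=(\phi-\phi_*)e_0$. This is a nonzero element of the domain of $L$, orthogonal to $e_0$. With $h=(f,\psi)_\fH=(f_1,\psi)_\fH$, the equation gives
\[
f_0'=-i\al(\phi_*f_0+h),\qquad h'=(f_1,L\psi)_\fH-i\al\bigl(f_0\|\psi\|_\fH^2+(f_1,\phi\psi)_\fH\bigr).
\]
For $s\ge s_*$ we have $|\al|\ge1$, and $\al'=\al$. Hence
\[
\frac d{ds}\frac{\im(\bar f_0h)}\al\le-\|\psi\|_\fH^2|f_0|^2+C\|f\|_\fH\|f_1\|_\fH .
\]
For a small absolute constant $b_0$, the functional $\|f\|_\fH^2+b_0\al^{-1}\im(\bar f_0h)$ is thus equivalent to $\|f\|^2_\fH$, and its derivative is at most $-c\|f\|_\fH^2$. This proves the lemma with $\fH$ in place of $L^2_2$, for some $\ga_0\le\frac1{10}$.

Now let $\omega=(1+z^2)^2$. Then
\[
\re\int\omega\bar fLf=-\int\omega|f_z|^2+\int\bigl(\tfrac12\omega''-\tfrac14(z\omega)'+\omega\bigr)|f|^2,
\]
and the last coefficient is asymptotic to $-\frac14\omega$ as $z\to\infty$. So there is a potential $Q=R\mathbf 1_{[0,R]}$, with $R$ absolute, such that the solution of
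\[
g_s+i\al\phi g-Lg+Qg=0,\qquad g(s')=f(s'),
\]
satisfies $\|g(s)\|_2\le e^{-(s-s')/5}\|f(s')\|_2$. The difference $f-g$ vanishes at $s'$. It solves equation (a) with the source $(Q-\iota P)g$, or equation (b) with the source $Qg$. Both $Q$ and $P$ are bounded from $L^2_2$ to $\fH$. Since $\vartheta(s,r)\ge\vartheta(s,s')-(r-s')$,
\[
\|(f-g)(s)\|_\fH\lesssim\|f(s')\|_2\int_{s'}^se^{-\ga_0\vartheta(s,r)-(r-s')/5}dr\lesssim e^{-\ga_0\vartheta(s,s')}\|f(s')\|_2 .
\]
As $\fH\subset L^2_2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{maxreg}]
The energy estimate in $L^2_1$ gives
\[
\frac d{ds}\|f\|_1^2+2\Lam\|f\|_1^2+2\|f_z\|_1^2\le C\|f\|_1^2+2\|F\|_1\|f\|_1 .
\]
This inequality, and its product with $\Lam$, control $\|f\|_{L^\infty L^2_1}$, $\|f_z\|_{E_1}$ and $\|\Lam f\|_{E_1}$.

The function $\sqrt{1+z^2}\,f$ satisfies the same boundary condition as $f$. It solves \eqref{model} with a source bounded by $C(\w z|F|+\w z|f|+|f_z|)$. Hence it suffices to prove the unweighted bound
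\begin{equation}\label{unw}
\sup_I\|f_z\|^2+\int_I\|f_{zz}\|^2\lesssim\|f_z(s_1)\|^2+|\al(s_1)|^{2/3}\|f(s_1)\|^2+\int_I\bigl(\|f\|^2+\|F\|^2\bigr).
\end{equation}
By complex conjugation we may assume that $\al\ge0$. Put $\rho=(\al\phi')^{1/3}$, so that $\rho_s=\rho/3$ and $\rho_z=-z\rho/6$. Testing \eqref{model} with $-f_{zz}$ gives
\begin{equation}\label{h1}
\Bigl(\frac d{ds}+2\Lam\Bigr)\|f_z\|^2+2\|f_{zz}\|^2\le2\|\rho^2f\|\|\rho f_z\|+2\|F\|\|f_{zz}\| .
\end{equation}
Next, we have
\[
\tfrac12(\rho^2)_s+\tfrac12(\rho^2)_{zz}+\tfrac14(z\rho^2)_z=\bigl(\tfrac5{12}-\tfrac{z^2}{36}\bigr)\rho^2 .
\]
The favorable sign of $z^2$ is due to the direction of the drift. Testing with $\rho^2f$ therefore gives
\begin{equation}\label{h2}
\Bigl(\frac d{ds}+2\Lam\Bigr)\|\rho f\|^2+2\|\rho f_z\|^2+\frac1{18}\|z\rho f\|^2\le\|\rho f\|^2+2\|F\|\|\rho^2f\| .
\end{equation}

To control $\|\rho^2f\|$ we use a cross term. Let $0\le\chi_0\le1$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Set
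\[
\sigma=\rho\,\chi_0(z\rho)\,\chi_0(\rho/z).
\]
On the support of $\sigma$ we have $z\le2\rho$ and $1/z\le2\rho$. Thus
\[
0\le\sigma\le\rho,\qquad |\sigma_s|\lesssim\rho,\qquad |\sigma_z|\lesssim\rho^2,\qquad z|\sigma_z|\lesssim\rho^3,
\]
and $\sigma$ vanishes near $z=0$. For $\mathcal C=\re(i\sigma f,f_z)$, an integration by parts yields
\[
\Bigl(\frac d{ds}+2\Lam\Bigr)\mathcal C+\int\sigma\rho^3|f|^2=\re(i\sigma_sf,f_z)-\re\bigl(2i\sigma f_z+i\sigma_zf,\ f_{zz}+F-\tfrac z2f_z\bigr).
\]
Since $\re(i\sigma f_z,zf_z)=0$, we obtain
\begin{equation}\label{h3}
\begin{aligned}
\Bigl(\frac d{ds}+2\Lam\Bigr)\mathcal C+\int\sigma\rho^3|f|^2\le{}&C\bigl(\|\rho^2f\|+\|\rho f_z\|\bigr)\bigl(\|f_{zz}\|+\|F\|\bigr)\\
&+C\bigl(\|\rho^2f\|+\|f\|\bigr)\|\rho f_z\| .
\end{aligned}
\end{equation}

We claim that
\begin{equation}\label{h4}
\|\rho^2f\|^2\lesssim\int\sigma\rho^3|f|^2+\|z\rho f\|^2+\|\rho f_z\|^2+\|f\|^2 .
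\end{equation}
Let $\rho_0=\rho(s,0)=\max_z\rho$. If $\rho_0\le10$ the claim is trivial. Otherwise, the regions $\{\sigma=\rho\}$ and $\{\rho\le z\}$ are covered by the first two terms on the right. In the remaining region we have $z\rho<1$ and $z<\rho$. Hence $z<1$, $\rho\ge\rho_0/2$ and $z\le2/\rho_0$ there. Now $\rho\ge\rho_0/2$ on $[0,4/\rho_0]$, and $\sigma=\rho$ on $[2/\rho_0,4/\rho_0]$. So \eqref{h4} follows from Poincar\'e's inequality
\[
\int_0^{2/\rho_0}|f|^2\lesssim\int_{2/\rho_0}^{4/\rho_0}|f|^2+\rho_0^{-2}\int_0^{4/\rho_0}|f_z|^2 .
\]

Finally let $\mathcal E=\|f_z\|^2+b_1\mathcal C+b_2\|\rho f\|^2$, with $0<b_1\le1$ and $b_2\ge18$. Then $\mathcal E$ is equivalent to $\|f_z\|^2+\|\rho f\|^2$. Form the corresponding combination of \eqref{h1}, \eqref{h3} and \eqref{h2}. By \eqref{h4}, its left side is at least
\[
\mathcal E'+2\|f_{zz}\|^2+c_1b_1\|\rho^2f\|^2+b_2\|\rho f_z\|^2-\|f\|^2
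\]
for an absolute $c_1>0$. Choose $b_1$ so small that the term $Cb_1\|\rho^2f\|\|f_{zz}\|$ is absorbed. Apart from $b_2\|\rho f\|^2$, every other term on the right has a factor $\|\rho f_z\|$ or $\|F\|$. So for $b_2$ large enough, Young's inequality gives
\[
\mathcal E'+\|f_{zz}\|^2\le C\bigl(\mathcal E+\|f\|^2+\|F\|^2\bigr).
\]
Gronwall's lemma yields \eqref{unw}.
\end{proof}

\section{The proof of the uniqueness part of Theorem \ref{main} and of Corollary \ref{cor}}\label{s4}

\begin{proof}[Proof of the uniqueness part of Theorem \ref{main}]
The argument is the usual Cauchy--Kowalevskaya iteration, and it needs no smallness. Let $u^1,u^2$ be analytic solutions on $[0,T]$ with the same data, both holomorphic in $|\im x|<2r$. Their difference $w$ satisfies
\[
w_t-w_{yy}=-u^1\cdot\nh w-w\cdot\nh u^2-v^1w_y-(v^1-v^2)u^2_y ,
\]
also for complex $x$. Put
\[
k(t)=1+\sum_{i=1,2}\sup_{|\im x|<2r}\|(u^i-u^\ka)(t,x)\|_{H^1_1}\in L^2(0,T).
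\]
For $|\im x|<r$, Cauchy's inequality and the embedding $L^2_1\subset L^1$ give
\[
\|u^1\|_{L^\infty_y}+\|\nh u^2\|_{L^\infty_y}+\|u^2_y\|_1\le Ck,\quad \|v^1\|_{L^\infty_y}\le C,\quad \|v^1-v^2\|_{L^\infty_y}\le C\|\nh w\|_1 .
\]
We perform the energy estimate in $L^2_1$ at fixed $x$, and absorb $v^1w_y$ by the dissipation. This gives
\[
\frac d{dt}\|w\|_1^2\le Ck\|w\|_1\bigl(\|w\|_1+\|\nh w\|_1\bigr).
\]
Let $n(t,r')=\sup_{|\im x|<r'}\|w(t,x)\|_1$. Then, for $r'<r''\le r$,
\[
n(t,r')\le\frac C{r''-r'}\int_0^tk(t')\,n(t',r'')\,dt' .
\]
Iterating $m$ times with equal steps between $r/2$ and $r$, we get
\[
n(t,r/2)\le\frac1{m!}\Bigl(\frac{2Cm}r\int_0^tk\Bigr)^m\sup_{t'\le T}n(t',r).
\]
The right side tends to $0$ if $\int_0^tk<r/(2eC)$. For such $t$, $w$ vanishes on the whole strip by analytic continuation. Finitely many repetitions cover $[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
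Let $u^s$ be the solution of the Dirichlet heat equation with datum $\ve\chi\e$. We use \cite[Theorem 1.1]{ZZ} together with the a priori bound at the end of its proof in \cite[Section 3]{ZZ}. They state that, under \eqref{ZZhyp} and for small $\ve$, System \eqref{P} has a solution $u=u^s+w$ on an interval containing $[0,1]$, and that on this interval
\begin{equation}\label{ZZest}
\|e^\Psi e^{\frac\de2|D|}w\|_{L^\infty_t(\cB^{\frac{d-1}2,0})}+\|e^\Psi e^{\frac\de2|D|}\p_yw\|_{L^2_t(\cB^{\frac{d-1}2,0})}\le C\ve,
\end{equation}
where $\Psi=\frac{1+y^2}{8(1+t)}$. (The Chemin--Lerner norms used there dominate these norms.) H\"older's inequality on dyadic rings gives
\begin{equation}\label{emb}
\|\widehat f\|_{L^p_\xi L^2_y}\lesssim\|f\|_{\cB^{(d-1)(\frac1p-\frac12),0}},\qquad 1\le p\le2 .
\end{equation}
Taking $p=1$, we see that $u$ is an analytic solution, and that $\|w(t_1)\|_{\cA^1_{\de/2}}\le C\ve$ for some $t_1\in[\frac12,1]$. Moreover $\|u^s(t_1)-\ve\phi\e\|_\cH\le C\ve$. Hence Theorem \ref{main} applies to the datum $u(t_1)$, with $\ka=\ve$ and with $(\ve,\de)$ replaced by $(C\ve,\de/4)$. The lower bound on $\ka$ holds for small $\ve$. Together with uniqueness, this proves all the assertions except the last one.

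For the last one, let $d=3$ and $p=2/(1+\sigma)$. Since $u^s$ has no cross flow,
\[
\p_tw^\perp-\p_y^2w^\perp=F:=-u\cdot\nh w^\perp-v\,\p_yw^\perp .
\]
We insert the weight $e^{\de|\xi|/2}$ in all the following norms, and use \eqref{ZZest} and \eqref{emb}. The function $\widehat{\nh w}$ is $O(\ve)$ in $L^\infty_tL^2_\xi L^2_2$, and hence $\widehat v$ is $O(\ve)$ in $L^\infty_tL^2_\xi L^\infty_y$. Also $\widehat u$ is $O(\ve)$ in $L^2_tL^1(\nu;L^\infty_y)$, and $\widehat{\p_yw}$ is $O(\ve)$ in $L^2_tL^1_\xi L^2_2$. By Young's inequality,
\[
\|e^{\de|\xi|/2}\widehat F\|_{L^2_\xi L^2(0,1;L^2_2)}\le C\ve^2 .
\]
For each $\xi$, the smoothing property of the heat equation gives
\[
\|\widehat{w^\perp}(t_1,\xi)\|_\cH\le C\|\widehat{w_0^\perp}(\xi)\|_2+C\|\widehat F(\cdot,\xi)\|_{L^2(0,1;L^2_2)} .
\]
By \eqref{emb} and H\"older's inequality in $\xi$,
\[
\|w^\perp(t_1)\|_{\cA^p_{\de/4}}\le C\|e^{\frac{1+y^2}8}e^{\de|D|}w_0^\perp\|_{\cB^{\sigma,0}}+C\ve^2 .
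\]
Part (3) of Theorem \ref{main} now applies, provided that the constant $c$ of the corollary is small enough.
\end{proof}

\section{The proof of Theorem \ref{blow}}\label{s5}

Let $u$ be an analytic solution on $[0,T]$ with $T>1$. By uniqueness it is odd in $x$. Set $a=-\p_xu|_{x=0}$ and $\mathsf A=\int_0^ya\,dy'$. Differentiating \eqref{P} at $x=0$, we obtain the equation of E and Engquist \cite{EE}:
\begin{equation}\label{EE}
a_t=a_{yy}+a^2-\mathsf Aa_y,\qquad a|_{y=0}=0 .
\end{equation}
Here $a\in L^\infty_tL^2_1$ and $a_y\in L^2_tL^2_1$. In particular $\mathsf A$ is bounded.

\medskip\noindent$\bullet$ \underline{Estimate of the nonlocal term}\par\smallskip

Let $\varphi(y)=y/(1+y^3)$ and $h(y)=y^2/(1+y^3)$. Expanding $\int\varphi(a-h\mathsf A)^2\ge0$ and integrating by parts, we get
\[
\int\varphi a^2\ge-\int\bigl((\varphi h)'+\varphi h^2\bigr)\mathsf A^2=\int\frac{y^2(2y^3-3)}{(1+y^3)^3}\mathsf A^2 .
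\]
On the other hand, $\varphi''=y^2(6y^3-12)/(1+y^3)^3$. Therefore
\begin{equation}\label{hardy}
\int\varphi''\mathsf A^2\le3\int\varphi a^2 .
\end{equation}
By scaling, the same inequality holds with $R\varphi(y/R)$ in place of $\varphi$.

\medskip\noindent$\bullet$ \underline{Estimate of the linear terms}\par\smallskip

For $1\le R\le\sqrt T$, put
\[
\eta(\tau)=(1-\tau^2)_+^2,\qquad \psi=R\,\eta(t/R^2)\varphi(y/R),\qquad Q(R)=\iint\psi a^2\,dy\,dt .
\]
With $\tau=t/R^2$ and $z=y/R$, we have
\[
R\p_R\psi=R\bigl(2\tau|\eta'|\varphi+\eta\,(\varphi-z\varphi')\bigr),\qquad \varphi-z\varphi'=\frac{3z^4}{(1+z^3)^2}.
\]
Both terms are nonnegative, so
\[
\iint\frac{\psi_t^2+\psi_{yy}^2}{R\p_R\psi}\,dy\,dt\le\int_0^1\frac{|\eta'|}{2\tau}d\tau\int_0^\infty\varphi\,dz+\int_0^1\eta\,d\tau\int_0^\infty\frac{12(z^3-2)^2}{(1+z^3)^4}dz ,
\]
where the left integral is over $t<R^2$. The right side is finite and independent of $R$. By the Cauchy--Schwarz inequality,
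\begin{equation}\label{CS}
\iint|\psi_t+\psi_{yy}|\,|a|\le C\bigl(RQ'(R)\bigr)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{blow}]
We test \eqref{EE} with $\psi$. Since $-\int\psi\mathsf Aa_y=\int\psi a^2-\frac12\int\psi_{yy}\mathsf A^2$, we find
\[
\int\psi(0,y)a_0\,dy+\iint\bigl(2\psi a^2-\tfrac12\psi_{yy}\mathsf A^2\bigr)=-\iint(\psi_t+\psi_{yy})a .
\]
The first term is at least $m_0$, because $a_0\ge0$ and $R\ge1$. By \eqref{hardy} and \eqref{CS},
\[
\bigl(m_0+\tfrac12Q(R)\bigr)^2\le CRQ'(R).
\]
That is, $\frac d{dR}(m_0+\frac12Q)^{-1}\le-\frac1{2CR}$. Integrating over $[1,\sqrt T]$ gives $\log T\le4C/m_0$, which is the first assertion.

In cases (a) and (b), the lower bound on $T^*$ is part (1) of Theorem \ref{main}. In case (a), $m_0$ is a fixed positive multiple of $\ve$, which gives the upper bound. In case (b), uniqueness shows that the solution is independent of $x_1$. Then $u^\perp$ is an analytic solution of the two dimensional system in $(x_2,y)$ with zero outflow, and case (a) applies.
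\end{proof}

\end{document}
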